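\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\onto}{\twoheadrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
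\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The resolution property for gerbes]{The resolution property for gerbes over smooth algebraic spaces and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth separated complex Deligne--Mumford stack has the resolution property if and only if its underlying orbifold does. In particular, the Brauer group equals the cohomological Brauer group on every smooth separated algebraic space or Deligne--Mumford stack with the resolution property; no ample family of line bundles and no cover by Zariski open affines is required. We then show that the resolution property holds whenever the coarse space becomes a scheme \'etale locally over a quasi-projective base. This answers the questions of Grothendieck, of Edidin--Hassett--Kresch--Vistoli and of Totaro for all such stacks.
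\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In his lectures on the Brauer group \cite{Gro}, Grothendieck asked when every torsion class in $H^2(X,\mathbb{G}_m)$ is represented by an Azumaya algebra, that is, when $\Br(X)=\Br'(X)$. Edidin, Hassett, Kresch and Vistoli \cite{EHKV} showed that this amounts to asking whether $\mu_n$-gerbes over $X$ are quotient stacks, and raised the question for all separated Deligne--Mumford stacks. Totaro \cite{T} studied the stronger \emph{resolution property}, which requires every coherent sheaf to be a quotient of a vector bundle.

Gabber proved that $\Br=\Br'$ for affine schemes and separated unions of two affines \cite{Ga}, and later for schemes with an ample line bundle, see \cite{dJ}. Combined with the work of Kresch and Vistoli \cite{KV}, this shows that a smooth separated Deligne--Mumford stack in characteristic zero with quasi-projective coarse space is a quotient stack. Without an ample line bundle, the known results concern surfaces \cite{Sch,M1}, or hold after removing a closed subset of codimension three \cite{M2,MS}.

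The situation is better for \emph{orbifolds}, meaning smooth Deligne--Mumford stacks with trivial generic stabilizer. They are always quotient stacks \cite{EHKV}, and separated ones have the resolution property when the coarse space is a scheme \cite{T}. These theorems rest on jet bundles. The generic stabilizer acts trivially on jets, so the method gives no information about gerbes.

Here we show that the generic stabilizer creates no further obstruction. Our main result, Theorem \ref{thm:main}, says that a smooth separated complex Deligne--Mumford stack $\X$ has the resolution property as soon as it admits a proper quasi-finite morphism to a separated Deligne--Mumford stack $\Y$ that has it. Hence $\X$ has the resolution property if and only if its underlying orbifold does, and in that case $\Br(\X)=\Br'(\X)$; see Corollaries \ref{cor:rigid} and \ref{cor:brauer}. The base $\Y$ may be an algebraic space that is not a scheme, and may contain complete curves on which every line bundle has degree zero.

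Our second result, Theorem \ref{thm:local}, establishes the resolution property for every smooth separated Deligne--Mumford stack whose coarse space becomes a scheme \'etale locally over some quasi-projective scheme. We do not prove that every orbifold has the resolution property. For smooth stacks outside this class, what we obtain is the reduction of all three questions to that statement.

The proof combines two classical ways of producing vector bundles. The first is Serre's construction \cite{Se}, which removes singularities of a sheaf by an extension. The second is Maruyama's elementary transformation \cite{Mar}, which passes to the kernel of an epimorphism. Kernels and extensions are also the tools of \cite{dJ,M1,M2}. We apply them to perfect complexes, and lower the Tor-amplitude one step at a time. An epimorphism of the required kind costs a number of generators that is polynomial in a certain twist. A chain of Serre extensions, on the other hand, reduces the size of the singularities exponentially in the same twist.

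The paper is organized as follows. Section \ref{sec:background} fixes the notation and recalls the results we use on stacks with affine coarse space. In Section \ref{sec:bounded} we construct the vector bundles that take the place of an ample line bundle. Section \ref{sec:et} contains the induction on the amplitude and the proof of the main theorem. The applications to gerbes, Brauer groups and \'etale locally schematic stacks are given in Section \ref{sec:appl}.

\section{Background and notation}\label{sec:background}

\subsection{Stacks and perfect complexes}

A \emph{stack} is always a separated Deligne--Mumford stack of finite type over $\C$; this includes separated algebraic spaces of finite type. Points are closed points, and $G_x$ is the stabilizer of $x$. A \emph{subbundle} is a locally split subsheaf of a vector bundle. We write $A^n$ for $A^{\oplus n}$.

For a perfect complex $C$ and a point $x$, we let
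$$ H^j_x(C):=H^j(Lx^*C), $$
which is a finite dimensional representation of $G_x$. We say that $C$ has \emph{amplitude in} $[a,b]$ if $H^j_x(C)=0$ for all $x$ and all $j\notin[a,b]$. Equivalently, $C$ is locally a complex of finite free modules placed in degrees $a,\dots,b$. In that case $H^b_x(C)$ is the fibre at $x$ of the sheaf $\calh^b(C)$. Complexes with amplitude in $[0,0]$ are vector bundles. On a smooth stack of dimension $d$, every coherent sheaf is perfect with amplitude in $[-d,0]$. For $i\ge0$ we set
$$ \delta_i(C):=\max_x\ \sum_{j<-i}\dim H^j_x(C). $$

Let $t$ be a section of a line bundle $L$ on a stack $Z$, and let $Z_t$ be the open substack where $t\ne0$. The inclusion of $Z_t$ is affine, and cohomology commutes with filtered colimits. So for $A$ perfect and $B$ bounded with coherent cohomology,
\begin{equation}\label{eq:extend}
\Hom(A|_{Z_t},B|_{Z_t})=\varinjlim_c\ \Hom(A,B\otimes L^{\otimes c}),
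\end{equation}
where the transition maps are multiplication by $t$. We use \eqref{eq:extend} to extend both morphisms and identities between morphisms.

A vector bundle is \emph{full} if its fibre at each point $x$ contains every irreducible representation of $G_x$. Duals of full bundles are full, and so are their pullbacks along representable morphisms. A quotient stack carries a vector bundle $V$ on whose fibres the stabilizers act faithfully \cite{EHKV}. By Burnside's theorem, $\bigoplus_{j\le n}V^{\otimes j}$ is then full for $n\gg0$.

We rely on the following known results.

\begin{theorem}\label{thm:known}
Let $Z$ be a stack.
\begin{enumerate}
\item \textup{(Totaro \cite{T}, Gross \cite{Gr})} $Z$ has the resolution property if and only if $Z\simeq[Q/\GL_n]$ with $Q$ a quasi-affine scheme.
\item \textup{(Gabber, Kresch--Vistoli; see \cite[Theorem 4.4]{K})} If $Z$ is smooth and its coarse space is quasi-projective, then $Z$ is a quotient stack.
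\item \textup{(\cite[Theorem 2.18]{EHKV})} If $Z$ is smooth with trivial generic stabilizer, then $Z$ is a quotient stack.
\item \textup{(\cite[Proposition 4.6]{BN})} If $Z$ is smooth, then it is an \'etale gerbe over a smooth stack $Z^{\rm orb}$ with trivial generic stabilizer.
\end{enumerate}
\end{theorem}

We call $Z^{\rm orb}$ the \emph{underlying orbifold}. The morphism $Z\to Z^{\rm orb}$ is proper and quasi-finite.

\subsection{Stacks with affine coarse space}

Let $W$ be a stack of dimension $d$ with affine coarse space. Quasi-coherent sheaves on $W$ have no higher cohomology. Therefore $\Hom(V,C)=\Hom(V,\calh^0(C))$ for a vector bundle $V$ and a bounded complex $C$, and all short exact sequences of vector bundles split.

The next lemma is a crude version of the Forster--Swan bound.

\begin{lemma}\label{lem:generation}
Let $M$ be a vector bundle and $N$ a coherent sheaf on $W$. Assume that at every point $x$ the fibre of $N$ is a $G_x$-equivariant quotient of the fibre of $M$. Then there is an epimorphism $M^{d+1}\onto N$.
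\end{lemma}

\begin{proof}
Choose a point on each irreducible component of the support of $N$. At each of these points, the restriction map from $\Hom(M,N)$ to the space of equivariant maps between the fibres is surjective. Since $\C$ is infinite, some morphism $M\to N$ is surjective at all the chosen points. Its cokernel satisfies the same hypothesis and has support of smaller dimension. We conclude by induction.
\end{proof}

In particular, if $E$ is full and the fibres of $N$ have dimension at most $h$, then $N$ is a quotient of $E^{(d+1)h}$.

\begin{lemma}\label{lem:bottom}
Let $E$ be a full bundle on $W$. Let $C$ be a perfect complex with amplitude in $[-e,0]$ such that $\dim H^{-e}_x(C)\le h$ for all $x$. Then there is a morphism $C\to E^{(d+1)h}[e]$ that is injective on $H^{-e}_x$ for all $x$.
\end{lemma}

\begin{proof}
The fibre at $x$ of the sheaf $\calh^e(C^\vee)$ is dual to $H^{-e}_x(C)$. Hence this sheaf is a quotient of $(E^\vee)^{(d+1)h}$. Lift the epimorphism to a morphism $(E^\vee)^{(d+1)h}[-e]\to C^\vee$ and dualize.
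\end{proof}

\subsection{The Jouanolou device}\label{sec:setup}

Until the end of Section \ref{sec:et}, we fix a proper quasi-finite morphism of stacks
$$ f:\X\longrightarrow\Y, $$
where $\X$ is smooth and connected, and $\Y$ has the resolution property.

We recall the equivariant form of Jouanolou's construction \cite{J,T}. Write $\Y=[Q/\GL_n]$ with $Q$ quasi-affine, and embed $Q$ equivariantly as an open subscheme of an affine $\GL_n$-scheme $\overline Q$ of finite type. Let $R\subset\OO(\overline Q)$ be a finite dimensional subrepresentation whose zero locus is $\overline Q\setminus Q$. The dual of $R$ defines a vector bundle $\calv$ on $\Y$ with a nowhere vanishing section $s$. Let $P_\Y:=\Proj\Sym\calv$, regard $s$ as a section of $\OO(1)$, and let $W_\Y\subset P_\Y$ be the locus where $s\neq0$. Then
$$ W_\Y=\big[\{(q,r)\in\overline Q\times R \mid r(q)=1\}\,/\GL_n\big] $$
is the quotient of an affine scheme by $\GL_n$, so its coarse space is affine. Adding a trivial summand to $\calv$ replaces $W_\Y$ by $W_\Y\times\mathbb{A}^1$. We may thus assume that $\rk\calv=v+1$ with $v\ge1$.

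Base change along $f$ gives a $\mathbb{P}^v$-bundle and an open substack
$$ \pi:P\longrightarrow\X,\qquad W=\{s\ne0\}\subset P. $$
Both $P$ and $W$ are smooth; let $d$ be their dimension. The coarse space of $W$ is finite over that of $W_\Y$, hence affine. By Theorem \ref{thm:known}(2), there is a full bundle $E$ on $W$. We fix $E$, together with a coherent sheaf $\cale$ on $P$ such that $\cale|_W=E$.

For a complex $C$ on $\X$, we write $C(c):=\pi^*C\otimes\OO_P(c)$ and $C|_W:=(\pi^*C)|_W$. Twists are trivialized over $W$ by means of $s$. Finally, for $k\ge0$ we set
$$ A_k:=\pi_*\OO_P(k),\qquad a_k:=\rk A_k=\binom{k+v}{v}. $$

\begin{lemma}\label{lem:top}
Let $C$ be a perfect complex on $\X$ such that $E$ is a direct summand of $C|_W$. Let $T$ be a perfect complex on $\X$ with $\calh^j(T)=0$ for $j>0$. Then there are a vector bundle $V$ on $\X$ and a morphism $C\otimes V\to T$ that is surjective on $\calh^0$.
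\end{lemma}

\begin{proof}
By Lemma \ref{lem:generation}, for some $n$ there is a morphism $C^n|_W\to E^n\to T|_W$ that is surjective on $\calh^0$. By \eqref{eq:extend} it extends to $\pi^*C^n\to T(k)$ for some $k\geq0$. This corresponds to a morphism $u:C^n\otimes A_k^\vee\to T$ on $\X$. The original morphism factors through $u|_W$. Since $W\to\X$ is faithfully flat, $u$ is surjective on $\calh^0$.
\end{proof}

Our goal is therefore to find a complex $C$ as in Lemma \ref{lem:top} that is a vector bundle.

\section{A substitute for an ample line bundle}\label{sec:bounded}

If $\OO_P(1)$ were very ample, $\OO_P(b)$ would be a quotient of a trivial bundle whose rank is polynomial in $b$. In general $\OO_P(1)$ has negative degree on some curves. The following weaker statement will be enough. It comes from Beilinson's method of resolving the diagonal \cite{Be}.

\begin{proposition}\label{prop:bounded}
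There exist a vector bundle $B$ on $P$, an integer $b_0\ge1$ and a polynomial $N$ with non-negative integer coefficients with the following property. For every positive multiple $b$ of $b_0$, there is a subbundle $U_b\subset B^{N(b)}$ admitting an epimorphism $U_b\onto\OO_P(b)$.
\end{proposition}

\begin{proof}
It suffices to prove this on $P_\Y$ and pull back. The stack $P_\Y$ has the resolution property, being projective over $\Y$.

Choose $b_0$ divisible by the orders of all stabilizers. Then the divisor $\{s^{b_0}=0\}$ descends to a Cartier divisor on the coarse space of $P_\Y$. Compactify this coarse space using \cite{CLO}, and blow up the closure of the divisor. We obtain a proper algebraic space $Z$, a line bundle $\call$ on $Z$, and a morphism $g:P_\Y\to Z$ with $g^*\call\simeq\OO(b_0)$. Let $z:=\dim Z$.

Every coherent sheaf on $Z\times P_\Y$ is a quotient of some $F\boxtimes V$, with $F$ coherent on $Z$ and $V$ a vector bundle on $P_\Y$. To see this, write $P_\Y=[Q'/\GL_m]$ with $Q'$ quasi-affine. An equivariant coherent sheaf on $Z\times Q'$ is generated by its direct image on $Z$. That direct image is a direct sum of quasi-coherent sheaves tensored with irreducible representations of $\GL_m$. Finitely many coherent subsheaves of these summands suffice to generate.

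The graph $\Gamma\subset Z\times P_\Y$ of $g$ is a closed substack, so there is an exact sequence
\begin{equation}\label{eq:graph}
0\to F'\to F_{z+1}\boxtimes V_{z+1}\to\cdots\to F_0\boxtimes V_0\to\OO_\Gamma\to0,
\end{equation}
with $F'$ and the $F_j$ coherent, and the $V_j$ locally free. By the K\"unneth formula, each map $F_j\boxtimes V_j\to F_{j-1}\boxtimes V_{j-1}$ is a finite sum of external products of morphisms.

Let $b=nb_0$ with $n\ge1$. Fix an \'etale cover of $Z$ by an affine scheme, and denote by $\check C^\bullet$ the associated \v{C}ech complex. The complexes
$$ \check C^\bullet(F_j\otimes\call^{\otimes-n})\otimes_\C V_j,\qquad 0\le j\le z+1, $$
are the columns of a double complex of sheaves on $P_\Y$, the $j$-th one being placed in horizontal degree $-j$. Its total complex is the derived direct image of the middle part of \eqref{eq:graph}, twisted by $\call^{\otimes-n}$. Higher direct images vanish in degrees above $z$, so $F'$ contributes to its cohomology only in negative degrees. The total complex therefore has $\calh^0\simeq\OO(-b)$ and no cohomology in positive degrees.

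A complex of vector spaces is the direct sum of its cohomology and a contractible complex. There are finitely many columns, so the homological perturbation lemma allows us to cancel the contractible summands. We obtain a homotopy equivalent bounded complex of vector bundles $M^\bullet$ with
$$ M^i=\bigoplus_{j=0}^{z+1}H^{i+j}(Z,F_j\otimes\call^{\otimes-n})\otimes_\C V_j. $$
Put $K:=\coker(M^{-1}\to M^0)$. The sequence
$$ 0\to\OO(-b)\to K\to M^1\to\cdots\to M^z\to0 $$
is exact. Hence $K$ is a vector bundle and $\OO(-b)\subset K$ is a subbundle. So $U_b:=K^\vee$ surjects onto $\OO(b)$ and is a subbundle of $(M^0)^\vee$.

Take $B:=\bigoplus_jV_j^\vee$. It remains to note that $h^i(Z,F\otimes\call^{\otimes-n})=O(n^z)$ for every coherent sheaf $F$. For projective $Z$ this is \cite[Example 1.2.33]{L}. The general case follows from Chow's lemma, by induction on the dimension of the support of $F$.
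\end{proof}

\section{Elementary transformations of perfect complexes}\label{sec:et}

We keep the notation of Section \ref{sec:setup}. The induction runs on the following condition.

\begin{definition}\label{def:He}
Let $e\ge0$. We say that $(\mathrm{H}_e)$ holds if, for every $i\in\{0,\dots,e\}$ and every $\varepsilon>0$, there are a perfect complex $C$ on $\X$ and an integer $p\ge1$ such that
\begin{enumerate}
\item $C$ has amplitude in $[-e,0]$;
\item $E^p[i]$ is a direct summand of $C|_W$;
\item $\delta_i(C)\le\varepsilon p$.
\end{enumerate}
\end{definition}

Replacing $C$ by a direct sum of copies of itself, we may take $p$ as large as we wish.

\subsection{Direct images}

Passing from $P$ to $\X$ improves the amplitude by one, provided the improvement has already been achieved over $W$.

\begin{proposition}\label{prop:push}
There is a constant $r$, depending only on $W\to\X$ and $E$, with the following property. Let $K$ be a perfect complex on $P$ with amplitude in $[-e-1,0]$. Assume that $K|_W$ has amplitude in $[-e,0]$ and admits $E^p[i]$ as a direct summand, where $p\ge1$. Then there are a perfect complex $C$ on $\X$ with amplitude in $[-e,0]$ and an integer $p'\ge1$ such that $E^{p'}[i]$ is a direct summand of $C|_W$ and
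$$ \frac{\delta_i(C)}{p'}\le r\cdot\frac{\delta_i(K|_W)+1}{p}. $$
\end{proposition}

\begin{proof}
Put $C_k:=R\pi_*K(k)$. For a point $x$ of $\X$, let $K_x$ be the derived restriction of $K$ to the fibre $P_x\simeq\mathbb{P}^v$. Then $H^j_x(C_k)=H^j(P_x,K_x(k))$.

By generic flatness and noetherian induction on an \'etale chart of $\X$, the sheaves $\calh^j(K_x)$ form a bounded family. So for $k\gg0$, uniformly in $x$, we have
$$ H^j_x(C_k)=H^0\big(P_x,\calh^j(K_x)(k)\big),\qquad \dim H^j_x(C_k)=\rk\calh^j(K_x)\cdot a_k+O(k^{v-1}). $$
The rank of $\calh^j(K_x)$ is $\dim H^j_w(K)$ for a general point $w$ of $P_x$, and such a point lies in $W$.

The complex $K_x$ is locally a complex of free modules starting in degree $-e-1$, so $\calh^{-e-1}(K_x)$ is torsion free. It has rank zero, hence it vanishes. For $k\gg0$ we conclude that $C_k$ has amplitude in $[-e,0]$ and that
\begin{equation}\label{eq:delta}
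\delta_i(C_k)\le\big(\delta_i(K|_W)+1\big)a_k.
\end{equation}

Next we exhibit a large direct summand of $C_k|_W$. Let $p_1:W\times_\X P\to W$ and $p_2:W\times_\X P\to P$ be the projections. The open substack $W\times_\X W$ has affine coarse space, and $p_2^*E$ is full on it. By Lemma \ref{lem:generation}, on this open substack $p_1^*E$ is a direct summand of $p_2^*E^{r_1}$ for some $r_1$ independent of $K$. So $p_1^*E^p[i]$ is a direct summand of $p_2^*K^{r_1}$ there. By \eqref{eq:extend}, for some $c$ there are morphisms
$$ (p_1^*E^p)(-c)[i]\longrightarrow p_2^*K^{r_1}\longrightarrow(p_1^*E^p)(c)[i] $$
on $W\times_\X P$ whose composition is multiplication by $s^{2c}$. Twisting by $\OO(k)$ with $k\geq c$ and applying $Rp_{1*}$ gives
$$ E^p\otimes A_{k-c}|_W\,[i]\longrightarrow C_k^{r_1}|_W\longrightarrow E^p\otimes A_{k+c}|_W\,[i]. $$
Up to the shift, the composition is the inclusion of a subbundle, and therefore splits. Thus $E^p\otimes A_{k-c}|_W\,[i]$ is a direct summand of $C_k^{r_1}|_W$.

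Let $\rho:=\rk E$, let $w$ be a point of $W$, and let $\chi$ be an irreducible representation of $G_w$. Since $E$ is full, every irreducible representation of $G_w$ has dimension at most $\rho$. So the tensor product of $\chi$ with the fibre of $A_{k-c}^\vee$ has at least $a_{k-c}/\rho$ irreducible summands, and each of them occurs in the fibre of $E$. It follows that $\chi$ occurs at least $a_{k-c}/\rho$ times in the fibre of $E\otimes A_{k-c}|_W$. It occurs at most $\rho a_k$ times in the fibre of $E^{a_k}$.

For $k\gg0$ we have $2a_{k-c}\ge a_k$. Lemma \ref{lem:generation} then shows that $E^{a_k}$ is a direct summand of $(E\otimes A_{k-c}|_W)^{r_2}$, where $r_2:=2\rho^2(d+1)$. Set $r:=r_1r_2$, $C:=C_k^r$ and $p':=pa_k$. The required inequality follows from \eqref{eq:delta}.
\end{proof}

\begin{corollary}\label{cor:start}
Condition $(\mathrm{H}_{2d})$ holds.
\end{corollary}

\begin{proof}
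The sheaf $\cale$ has amplitude in $[-d,0]$. Let $\cale'$ be the derived dual of a coherent extension of $E^\vee$ to $P$; it has amplitude in $[0,d]$. Take $K=\cale^p[i]$ if $0\le i\le d$, and $K=(\cale')^p[i]$ if $d<i\le2d$. In both cases $K$ has amplitude in $[-2d,0]$ and $K|_W=E^p[i]$. Apply Proposition \ref{prop:push} with $p\ge r/\varepsilon$.
\end{proof}

\subsection{An absorbing complex}

Fix $e\ge1$. We call a morphism of perfect complexes on $P$ or on $W$ \emph{injective at the bottom} if it is injective on $H^{-e}_w$ for every point $w$ of $W$. Nothing is required along $P\setminus W$.

In Serre's construction, the lowest Tor of a sheaf is removed by an extension with a vector bundle. The complex $\cala$ below plays the role of that bundle.

\begin{proposition}\label{prop:absorb}
Assume $(\mathrm{H}_e)$. Then there is a perfect complex $\cala$ on $P$ such that
\begin{enumerate}
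\item $\cala$ has amplitude in $[-e,0]$;
\item $\cala|_W$ has amplitude in $[-e+1,0]$;
\item some morphism $E[e]\to\cala|_W[1]$ is injective at the bottom.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the fixed data.}
Apply $(\mathrm{H}_e)$ with $i=e-1$, $\varepsilon=1/(4d+4)$ and $p\ge2$, and put $q:=\lfloor p/2\rfloor\geq p/4$. We get a complex $C$ on $\X$ with amplitude in $[-e,0]$ such that
$$ C|_W\simeq E^{2q}[e-1]\oplus C',\qquad (d+1)\dim H^{-e}_w(C')\le q\quad\text{for all } w. $$
By Lemma \ref{lem:bottom} there is a morphism $C|_W\to C'\to E^q[e]$ that is injective at the bottom. It vanishes on the first summand.

By $(\mathrm{H}_e)$ with $i=e$, there is a complex $T$ on $\X$ with amplitude in $[-e,0]$ such that $E^{q+1}[e]$ is a direct summand of $T|_W$. By $(\mathrm{H}_e)$ with $i=0$ and Lemma \ref{lem:top}, there are a complex $G$ on $\X$ with amplitude in $[-e,0]$ and a morphism $G\to T$ that is surjective on $\calh^0$.

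Let $B$, $b_0$ and $N$ be as in Proposition \ref{prop:bounded}. By Lemma \ref{lem:bottom}, for some $m$ there is a morphism $(\pi^*G\otimes B)|_W\to E^m[e]$ that is injective at the bottom.

By \eqref{eq:extend}, for a sufficiently large positive multiple $c$ of $b_0$, these data extend to morphisms on $P$
\begin{align*}
\iota&:\cale^{2q}[e-1]\longrightarrow C(c), & \eta&:\pi^*C\longrightarrow\cale^q(c)[e],\\
\tau&:\cale^{q+1}[e]\longrightarrow T(c), & \gamma&:\pi^*G\otimes B\longrightarrow\cale^m(c)[e].
\end{align*}
Here $\iota$ and $\tau$ are split monomorphisms over $W$, while $\eta$ and $\gamma$ are injective at the bottom. We denote twists, shifts and direct sums of these morphisms by the same letters. After increasing $c$ we also have
\begin{equation}\label{eq:zero}
\eta\circ\iota=0\quad\text{on } P.
\end{equation}

Since $N$ is a polynomial, we can now choose $\ell\ge1$ such that
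\begin{equation}\label{eq:choice}
m\cdot N(b)\le2^\ell q,\qquad\text{where } b:=(2\ell+2)c.
\end{equation}

\emph{Step 2: a chain of extensions.}
For $0\le j\le\ell$ we construct a complex $S_j$ on $P$ with amplitude in $[-e,0]$, together with a morphism
$$ \eta_j:S_j\longrightarrow\cale^{2^{\ell-j}q}\big((2j+1)c\big)[e] $$
that is injective at the bottom.

Let $S_0:=\pi^*G\otimes U_b$. We define $\eta_0$ as the composition of $S_0\to(\pi^*G\otimes B)^{N(b)}$ with $\gamma$, followed by the inclusion of a direct summand, which exists by \eqref{eq:choice}. It is injective at the bottom because $U_b\subset B^{N(b)}$ is a subbundle.

Suppose that $S_j$ and $\eta_j$ are given, with $j<\ell$. Put $n:=2^{\ell-j-1}$. The target of $\eta_j$ is a twist of $(\cale^{2q}[e])^n$, so we can define $S_{j+1}$ by a distinguished triangle
\begin{equation}\label{eq:chain}
C^n\big((2j+2)c\big)\longrightarrow S_{j+1}\longrightarrow S_j\xrightarrow{\ \iota\circ\eta_j\ }C^n\big((2j+2)c\big)[1].
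\end{equation}
Then $S_{j+1}$ has amplitude in $[-e,0]$, and $S_{j+1}\to S_j$ is surjective on $\calh^0$. By \eqref{eq:zero}, the morphism
$$ \eta:C^n\big((2j+2)c\big)\longrightarrow\cale^{nq}\big((2j+3)c\big)[e] $$
extends to $S_{j+1}$. Let $\eta_{j+1}$ be such an extension.

The last arrow of \eqref{eq:chain} is injective at the bottom. Hence, for $w\in W$,
\begin{equation}\label{eq:vanish}
H^{-e}_w(S_{j+1})\longrightarrow H^{-e}_w(S_j)\quad\text{is zero},
\end{equation}
and the first arrow of \eqref{eq:chain} is an isomorphism on $H^{-e}_w$. Therefore $\eta_{j+1}$ is injective at the bottom.

\emph{Step 3: the elementary transformation.}
Write $\tau=(\tau',\tau'')$ according to the decomposition $\cale^{q+1}=\cale^q\oplus\cale$. We have two morphisms from $S_\ell$ to $T(b)$, namely
$$ u_0:S_\ell\longrightarrow S_0=\pi^*G\otimes U_b\longrightarrow T(b),\qquad u_1:S_\ell\xrightarrow{\ \eta_\ell\ }\cale^q(b-c)[e]\xrightarrow{\ \tau'\ }T(b). $$
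The second arrow in $u_0$ is the tensor product of $G\to T$ with $U_b\onto\OO_P(b)$. Define $\cala$ by a distinguished triangle
$$ \cala\longrightarrow S_\ell\xrightarrow{\ u_0+u_1\ }T(b)\longrightarrow\cala[1]. $$

The morphism $u_0$ is surjective on $\calh^0$ over all of $P$. The morphism $u_1$ is zero on $\calh^0$, because $\cale$ is a sheaf and $e\ge1$. So $u_0+u_1$ is surjective on $H^0_y$ for every point $y$ of $P$, which proves (1).

Let $w\in W$. By \eqref{eq:vanish}, $u_0$ is zero on $H^{-e}_w$, whereas $u_1$ is injective on $H^{-e}_w$. This proves (2).

Finally, the image of $u_0+u_1$ in $H^{-e}_w(T(b))$ is contained in the image of $\tau'$. It therefore meets the image of $\tau''$ only in zero. The composition of $\tau''$ with $T(b)\to\cala[1]$, restricted to $W$, is the morphism required in (3).
\end{proof}

\subsection{Lowering the amplitude}

\begin{proposition}\label{prop:step}
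For $e\ge1$, condition $(\mathrm{H}_e)$ implies $(\mathrm{H}_{e-1})$.
\end{proposition}

\begin{proof}
Fix $\cala$ as in Proposition \ref{prop:absorb}, and let $0\le i\le e-1$. Put
$$ \kappa:=1+(d+1)\,\delta_i(\cala|_W). $$
Given $\varepsilon>0$, choose $C$ and $p\ge1/\varepsilon$ as in Definition \ref{def:He}, and write $C|_W\simeq E^p[i]\oplus C'$.

Let $m:=(d+1)\delta_i(C)$. Since $-e<-i$, Lemma \ref{lem:bottom} and Proposition \ref{prop:absorb}(3) give a morphism
$$ C|_W\longrightarrow C'\longrightarrow E^m[e]\longrightarrow\cala^m|_W[1] $$
that is injective at the bottom. Extend it to $\pi^*C\to\cala^m(c)[1]$ for some $c$, and form the distinguished triangle
$$ \cala^m(c)\longrightarrow K\longrightarrow\pi^*C\longrightarrow\cala^m(c)[1]. $$

The complex $K$ has amplitude in $[-e,0]$. For $w\in W$ we have $H^{-e}_w(\cala)=0$, and the last arrow is injective on $H^{-e}_w$. So $K|_W$ has amplitude in $[-e+1,0]$. Over $W$ the last arrow vanishes on $E^p[i]$, which is therefore a direct summand of $K|_W$. Moreover,
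$$ \delta_i(K|_W)\le\delta_i(C)+m\,\delta_i(\cala|_W)=\kappa\,\delta_i(C)\le\kappa\varepsilon p. $$

Proposition \ref{prop:push} now gives a complex $\widetilde C$ on $\X$ with amplitude in $[-e+1,0]$, and an integer $p'\ge1$, such that $E^{p'}[i]$ is a direct summand of $\widetilde C|_W$ and
$$ \delta_i(\widetilde C)\le r(\kappa+1)\varepsilon\,p'. $$
Neither $r$ nor $\kappa$ depends on $\varepsilon$, so $(\mathrm{H}_{e-1})$ follows.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f:\X\to\Y$ be a proper quasi-finite morphism of separated Deligne--Mumford stacks of finite type over $\C$. If $\X$ is smooth and $\Y$ has the resolution property, then $\X$ has the resolution property. In particular, $\X$ is the quotient of a quasi-affine scheme by $\GL_n$ for some $n$.
\end{theorem}

\begin{proof}
We may assume that $\X$ is connected. By Corollary \ref{cor:start} and Proposition \ref{prop:step}, condition $(\mathrm{H}_0)$ holds. So there is a vector bundle $C$ on $\X$ such that $E$ is a direct summand of $C|_W$. By Lemma \ref{lem:top}, every coherent sheaf on $\X$ is a quotient of $C\otimes V$ for some vector bundle $V$. The last assertion is Theorem \ref{thm:known}(1).
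\end{proof}

\section{Gerbes and Brauer groups}\label{sec:appl}

\subsection{Generic stabilizers}

\begin{corollary}\label{cor:rigid}
A smooth stack $\X$ has the resolution property if and only if $\X^{\rm orb}$ does.
\end{corollary}

\begin{proof}
Let $f:\X\to\X^{\rm orb}$ be the gerbe of Theorem \ref{thm:known}(4). If $\X^{\rm orb}$ has the resolution property, apply Theorem \ref{thm:main} to $f$.

For the converse, note that $f_*$ is given \'etale locally by taking invariants under a finite group. So $f_*$ is exact, preserves vector bundles, and satisfies $f_*f^*F=F$. An epimorphism $V\onto f^*F$ thus yields an epimorphism $f_*V\onto F$.
\end{proof}

For a stack $X$, let $\Br'(X)$ be the torsion subgroup of $H^2_{\text{\'et}}(X,\mathbb{G}_m)$, and let $\Br(X)\subset\Br'(X)$ be the subgroup of classes of Azumaya algebras.

\begin{corollary}\label{cor:brauer}
Let $X$ be a smooth separated algebraic space or Deligne--Mumford stack of finite type over $\C$. If $X$ has the resolution property, then $\Br(X)=\Br'(X)$.
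\end{corollary}

\begin{proof}
We may assume that $X$ is connected. By the Kummer sequence, a class $\alpha\in\Br'(X)$ comes from a $\mu_n$-gerbe $\X\to X$ for some $n$. Theorem \ref{thm:main} shows that $\X$ has the resolution property.

There is a non-zero coherent sheaf of weight one on $\X$: take a coherent subsheaf of the weight one part of the direct image of the structure sheaf of an \'etale chart. A vector bundle surjecting onto this sheaf has a non-zero weight one summand $V$. The algebra $\mathcal{E}nd(V)$ descends to an Azumaya algebra on $X$ of class $\pm\alpha$, the sign depending on conventions; compare \cite[Theorem 3.6]{EHKV}.
\end{proof}

\subsection{Stacks that are \'etale locally schematic}

We now verify the hypothesis of Corollary \ref{cor:rigid} for a class of stacks whose coarse spaces need not be schemes. For orbifolds and $S=\Spec\C$, the next result is due to Totaro \cite{T}. The use of jets is in the spirit of \cite{EHKV}.

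\begin{theorem}\label{thm:local}
Let $\X$ be a smooth stack with coarse space $X$. Assume that there are a morphism $X\to S$ to a quasi-projective scheme and an \'etale cover $S'\to S$ such that $X\times_SS'$ is a scheme. Then $\X$ has the resolution property, $\X$ is a quotient stack, and $\Br(\X)=\Br'(\X)$.
\end{theorem}

\begin{proof}
The orbifold $Y:=\X^{\rm orb}$ also has coarse space $X$. By Theorem \ref{thm:known}(1) and Corollaries \ref{cor:rigid} and \ref{cor:brauer}, it suffices to show that $Y$ has the resolution property.

Let $F$ be a coherent sheaf on $Y$ and let $y$ be a point. It is enough to find a morphism from a vector bundle to $F$ that is surjective at $y$. Choose a line bundle $H$ on $S$ and a section $t$ of $H$ such that $S_t$ is an affine neighbourhood of the image of $y$. Replace $S'$ by an affine open subscheme that maps into $S_t$ and still covers the image of $y$. Put $Y':=Y\times_SS'$. By flat base change and \eqref{eq:extend}, every coherent sheaf $F_1$ on $Y$ satisfies
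\begin{equation}\label{eq:basechange}
H^i(Y',F_1|_{Y'})=\Big(\varinjlim_kH^i(Y,F_1\otimes H^{\otimes k})\Big)\otimes_{\OO(S_t)}\OO(S').
\end{equation}
Here $H$ is trivialized on $Y'$ by $t$. We call a vector bundle on $Y'$ \emph{global} if it is the pullback of a vector bundle on $Y$.

\emph{Step 1.} Let $0\to U'\to U\to V''\to0$ be an exact sequence of vector bundles on $Y'$, where $V''$ is global and $U'$ is a subbundle of a global bundle $V'$. We claim that $U$ is a subbundle of a global bundle.

Pushing out along $U'\into V'$, we may assume that $U'=V'$. By \eqref{eq:basechange}, the extension class is $\sum_{j=1}^nc_j\xi_j$, with $c_j\in\OO(S')$ and $\xi_j\in\Ext^1_Y(V'',V'\otimes H^{\otimes k})$. Let $V_1$ be the extension of $(V'')^n$ by $V'\otimes H^{\otimes k}$ on $Y$ with class $(\xi_1,\dots,\xi_n)$. Then $U$ is the pullback of the extension $V_1|_{Y'}$ along $(c_1,\dots,c_n):V''\to(V'')^n$. It is therefore a subbundle of $V_1|_{Y'}\oplus V''$.

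\emph{Step 2.} For every effective divisor $D$ on $Y'$, we claim that $\OO(D)$ and $\OO(-D)$ are quotients of global bundles.

Let $J^k$ be the bundle of $k$-jets of sections of $\OO(D)$. If $k$ is at least the maximal multiplicity of $D$, the $k$-jet of the equation of $D$ vanishes nowhere. So $\OO(-D)$ is a subbundle of $J^k(-D)$. The latter is filtered by subbundles with graded pieces $\Sym^j\Omega_{Y'}$, and these are global because $Y'\to Y$ is \'etale. By Step 1 and induction on the length of the filtration, $\OO(-D)$ is a subbundle of a global bundle. Dualizing proves the claim for $\OO(D)$.

Now choose an effective divisor $D_0$ on $Y$ with $D_0|_{Y'}\ge D$, for instance a multiple of the closure of the image of $D$. Then
$$ \OO(-D)=\OO(D_0|_{Y'}-D)\otimes\OO(-D_0)|_{Y'} $$
is a quotient of a global bundle as well.

\emph{Step 3.} By Theorem \ref{thm:known}(3), there is a full bundle $E_Y$ on $Y$. The coarse space of $Y'$ is a separated normal scheme. So $Y'$ is covered by finitely many dense open substacks with affine coarse space. The inclusion of each of them is an affine morphism and $Y'$ is smooth, so each complement is the support of a divisor.

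By Lemma \ref{lem:generation} and \eqref{eq:extend}, the sheaf $F|_{Y'}$ is a quotient of a finite sum of bundles $E_Y|_{Y'}(-D)$ with $D$ effective. By Step 2, there is an epimorphism $V|_{Y'}\onto F|_{Y'}$ for some vector bundle $V$ on $Y$. By \eqref{eq:basechange}, it is an $\OO(S')$-linear combination of finitely many morphisms $V\otimes H^{\otimes-k}\to F$ defined on $Y$. The images of these morphisms together generate $F$ at $y$.
\end{proof}

\begin{example}
Let $X$ be a smooth algebraic space admitting a proper morphism to a quasi-projective scheme $S$ with fibres of dimension at most one. An ample line bundle on a fibre lifts to the formal neighbourhood of that fibre, because $H^2$ vanishes on it. By Grothendieck's existence theorem and Artin approximation, $X\to S$ is then projective \'etale locally on $S$.

Theorem \ref{thm:local} shows that every smooth stack with coarse space $X$ is a quotient stack, and that $\Br(X)=\Br'(X)$. This applies to all small resolutions of nodal projective threefolds, including those that are not schemes. Brauer classes on such resolutions occur in the study of elliptic threefolds \cite{Ca}.
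\end{example}

\end{document}
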